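\documentclass[a4paper,11pt]{amsart}
\title[Gepner type stability via elementary modifications]{Gepner type
stability conditions via elementary modifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{step}{Step}
\newtheorem{sstep}{Step}

\newcommand{\bB}{\mathcal{B}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\rR}{\mathcal{R}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\newcommand{\oP}{\overline{\mathcal{P}}}
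\newcommand{\cneq}{\mathrel{:=}}
\newcommand{\HMF}{\mathrm{HMF}^{\mathrm{gr}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{abstract}
We give a short proof that the category of graded matrix factorizations of a
weighted homogeneous isolated singularity carries a Gepner type Bridgeland
stability condition. This includes Toda's theorem on general cubic fourfolds
containing a plane. The proof is an induction on the number of variables, in
which a stability condition is lifted from a coordinate hyperplane by
elementary modifications of matrices and one tilting.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation and results}
Consider a graded polynomial ring and a homogeneous element of degree $d\ge 1$,
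\begin{align*}
W \in A \cneq \mathbb{C}[x_1, \cdots, x_n], \quad
\deg x_i=a_i \in \mathbb{Z}_{\ge 1}.
\end{align*}
A graded matrix factorization $E$ of $W$ is a pair of maps of finitely
generated graded free $A$-modules
\begin{align}\label{MF}
E^0 \stackrel{\delta}{\to} E^1 \stackrel{\delta}{\to} E^0(d)
\end{align}
whose composition in either order is the multiplication by $W$. Such objects
form a triangulated category $\HMF(W)$, on which the grade shift
$\tau(E)=E(1)$ is a $d$-th root of $[2]$. Writing
$E^i=\bigoplus_j A(n_j^i)$, we set
\begin{align*}
Z_G(E) \cneq \sum_j \zeta^{n_j^0}-\sum_j \zeta^{n_j^1}, \quad
\zeta \cneq e^{2\pi\sqrt{-1}/d}.
\end{align*}
This is the supertrace central charge of Walcher~\cite{Wal}. It satisfies
$Z_G(\tau E)=\zeta Z_G(E)$, and Toda conjectured that this symmetry comes from
a symmetry of a Bridgeland stability condition~\cite{Bri}
(cf.~\cite[Conjecture~1.2]{TGep}, \cite[Conjecture~1.1]{TOK}):
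\begin{conj}\label{conj}
If $W$ has an isolated singularity at the origin, then $Z_G$ is the central
charge of a stability condition
\begin{align*}
\sigma_G=(Z_G, \{\pP_G(\phi)\}_{\phi\in\mathbb{R}}) \in \Stab(\HMF(W))
\end{align*}
such that $\tau\pP_G(\phi)=\pP_G(\phi+2/d)$ for all $\phi$.
\end{conj}
Here $\Stab$ is the space of numerical stability conditions having the support
property on the full numerical Grothendieck group. One says that $\sigma_G$ is
of \textit{Gepner type}.

The first cases were obtained in~\cite{Tak}, \cite{KST}, \cite{TGep}.
Toda~\cite[Theorem~1.2]{TOK} then proved Conjecture~\ref{conj} for the equation
of a general cubic fourfold containing a plane. His proof transports $\tau$ and
$Z_G$ to a twisted K3 surface through the equivalences of Orlov and Kuznetsov.
Later, cubic fivefolds were treated by P.~Liu~\cite{PLiu}, and quintic
threefolds in~\cite{OAI}.

Two recent preprints cover all smooth cubic fourfolds. Wu~\cite{Wu} proves the
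conjecture for smooth Fano hypersurfaces of degree $3$, $4$, $6$ and dimension
at least three. Aravena-Liu-Tevelev~\cite{ALT} prove it for all smooth
hypersurfaces in projective spaces, and for smooth double covers. Both begin
with a stability condition on a product: a product of elliptic curves
in~\cite{Wu}, and a tensor product of $A_{d-1}$ quiver categories
in~\cite{ALT}. They pass from the product to a Fermat polynomial by a
Thom-Sebastiani equivalence and a descent along a finite group. Finally they
write $W$ as a sum of powers of linear forms, and restrict the stability
condition along a flag of linear sections of the Fermat hypersurface.

In this paper we argue directly with the matrices (\ref{MF}), and prove:
\begin{thm}\label{thm:main}
Conjecture~\ref{conj} holds for all $n$, $d$ and all weights $a_i$. In
particular it holds for every smooth cubic fourfold
$(W=0)\subset\mathbb{P}^5$, whether or not it contains a plane.
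\end{thm}
The proof involves no equivalence of categories, no Bogomolov-Gieseker type
inequality and no auxiliary Fermat polynomial. The only stability condition it
starts from is the obvious one on graded vector spaces. Apart from the
formalism of t-structures and tilting, we quote one result: the Riemann-Roch
theorem, which serves only to know that the numerical Grothendieck group has
finite rank. Arbitrary degrees and weights cost no extra work, and we are not
aware of an earlier proof for arbitrary weights.

\subsection{Strategy for Theorem~\ref{thm:main} via elementary modifications}
Let $r(E)$ be the smallest value of $\rank E^0+\rank E^1$ in the isomorphism
class of $E\in\HMF(W)$. Theorem~\ref{thm:main} is deduced from the following
statement. It makes no assumption on the singularities, and is therefore suited
to an induction on $n$.
\begin{thm}\label{thm:ind}
Let $n\ge 0$, and let $W\in A$ be any homogeneous element of degree $d$,
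possibly zero. There are a pre-stability condition $(Z_G,\pP_G)$ on $\HMF(W)$
and a constant $C>0$ such that, for all $\phi\in\mathbb{R}$ and
$E\in\pP_G(\phi)$,
\begin{align*}
\tau\pP_G(\phi)=\pP_G(\phi+2/d), \quad r(E)\le C\lvert Z_G(E)\rvert.
\end{align*}
\end{thm}
The case $n=0$ is immediate. For $n\ge1$ we put $x=x_n$, and consider the
restriction $\ov{E}=E/xE$ to the hyperplane $x=0$. It preserves $Z_G$ and $r$,
and by induction $\ov{E}$ has a Harder-Narasimhan filtration.

The first step is to lift t-structures (Proposition~\ref{prop:lift}). We show
that the objects $E$ for which $\ov{E}$ has phases $\le t$ form one half of a
t-structure. To construct the truncation of $E$, we put $\delta$ in a block
form adapted to the truncation of $\ov{E}$, and repeat the elementary
modification
\begin{align*}
\begin{pmatrix} \delta_{11} & \delta_{12} \\ x\delta_{21} & \delta_{22}
\end{pmatrix}
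\longmapsto
\begin{pmatrix} \delta_{11} & x\delta_{12} \\ \delta_{21} & \delta_{22}
\end{pmatrix}.
\end{align*}
Eventually this only moves the degrees of the two blocks of $\ov{E}$ apart, and
then the lower left entry must vanish.

The second step is to tilt these t-structures according to the sign of
$\Imm(e^{-\sqrt{-1}\pi\phi}Z_G)$ (Proposition~\ref{prop:torsion}). The tilted
t-structures are the ones of the required stability condition. We treat all
$\phi$ at once, so the Gepner type property holds by construction.

In Section~\ref{sec:pre} we fix the notation. The two steps are carried out in
Sections~\ref{sec:lift} and~\ref{sec:const}. The Appendix compares $r(E)$ with
the numerical class of $E$.

\subsection{Relation to existing methods}
The modifications in the first step, and the way they stabilize, follow
Langton's proof of semistable reduction~\cite{Lan}, which was adapted to
t-structures by Abramovich-Polishchuk~\cite{AP}. Extending a heart over one
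more dimension and then tilting it is also the pattern of Y.~Liu's
construction on products with a curve~\cite{YLiu}. The Fermat case
in~\cite{ALT} is likewise built one variable at a time.

The interplay between a hyperplane and the phase shift of the twist functor is
used in~\cite{Li}, \cite{Wu}, \cite{ALT} to \textit{restrict} stability
conditions. Here we go in the opposite direction.

Our torsion pairs are those attached to a weight in the sense of
King~\cite{King}; see~\cite[Proposition~3.1]{BKT} for finite length categories.
Their use resembles the proof of Bridgeland's deformation
theorem~\cite[Section~7]{Bri}. As in~\cite{OAI}, a support estimate is
established before the Harder-Narasimhan property and is used to prove it. The
deduction of the full support property from a bound on $\Hom$ spaces is as
in~\cite{ALT}, \cite{Wu}, where it is attributed to Cheng.

\section{Preliminary}\label{sec:pre}
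This section collects the definitions and a few elementary facts. By the
\textit{fiber} of a morphism $f$ we mean $\Cone(f)[-1]$. By the octahedral
axiom, the fibers of $f$, $g\circ f$ and $g$ form a distinguished triangle, in
this order.

\subsection{t-structures and stability conditions}
Let $\dD$ be a triangulated category. We write a t-structure as a pair
$(\uU,\vV)$ of strictly full subcategories such that $\uU[1]\subset\uU$,
$\vV[-1]\subset\vV$, $\Hom(\uU,\vV)=0$, and each object $E$ fits into a
distinguished triangle $E'\to E\to E''$ with $E'\in\uU$, $E''\in\vV$. Its heart
is $\bB=\uU\cap\vV[1]$. If $(\tT,\fF)$ is a torsion pair on $\bB$, then its
\textit{tilting}
\begin{align}\label{tilt}
(\langle\uU[1],\tT\rangle_{\rm{ex}},\ \langle\fF,\vV\rangle_{\rm{ex}})
\end{align}
is a t-structure, whose two halves meet $\bB$ in $\tT$ and $\fF$
respectively~\cite{HRS}. The brackets denote the extension closure.

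By a \textit{chain} we mean a family of t-structures
$(\qQ_{>t},\qQ_{\le t})_{t\in\mathbb{R}}$ such that $\qQ_{>t}\subset\qQ_{>s}$
for $s\le t$, $\qQ_{>t+1}=\qQ_{>t}[1]$, and each object lies in some
\begin{align*}
\qQ(s,t]\cneq\qQ_{>s}\cap\qQ_{\le t}.
\end{align*}
Given $t_0>t_1>\cdots>t_l$ and $E\in\qQ(t_l,t_0]$, the truncations
$E_j\in\qQ_{>t_j}$ of $E$ form a filtration
\begin{align}\label{filt}
0=E_0\to E_1\to\cdots\to E_l=E
\end{align}
with factors $\Cone(E_{j-1}\to E_j)\in\qQ(t_j,t_{j-1}]$. Inserting one more
point in the subdivision replaces a factor by its two truncations. If
$t_0-t_l=1$, then (\ref{filt}) is a filtration by subobjects in the heart
$\qQ(t_l,t_0]$.

\begin{defi}\emph{(\cite{Bri})}
A pre-stability condition $(Z,\pP)$ on $\dD$ is a homomorphism
$Z\colon K(\dD)\to\mathbb{C}$ together with full additive subcategories
$\pP(\phi)$, $\phi\in\mathbb{R}$, such that:
\begin{itemize}
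\item $\pP(\phi+1)=\pP(\phi)[1]$, and $\Hom(\pP(\phi),\pP(\psi))=0$ for
$\phi>\psi$.
\item $Z(E)\in\mathbb{R}_{>0}e^{\sqrt{-1}\pi\phi}$ for $0\neq E\in\pP(\phi)$.
\item Each object has a finite filtration whose factors are non-zero objects of
$\pP(\phi_1),\cdots,\pP(\phi_l)$ with $\phi_1>\cdots>\phi_l$.
\end{itemize}
\end{defi}
These factors are called the Harder-Narasimhan (HN) factors, and the $\phi_i$
are their phases. For an interval $I$, the objects with all phases in $I$ form
an extension closed subcategory $\pP(I)$. The pairs $(\pP(>t),\pP(\le t))$ form
a chain, whose truncation triangles we write as $F_{>t}\to F\to F_{\le t}$. We
put
\begin{align*}
w_{\phi}(F)\cneq\Imm\bigl(e^{-\sqrt{-1}\pi\phi}Z(F)\bigr).
\end{align*}
\begin{lem}\label{lem:bound}
If $K\to F\to G$ is a distinguished triangle with $G\in\pP(\le\phi+1)$, then
$w_{\phi}(K_{>\phi})\le w_{\phi}(F_{>\phi})$.
\end{lem}
\begin{proof}
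Let $\hH^i$ be the cohomology with respect to the heart $\pP(\phi,\phi+1]$, on
which $w_{\phi}\ge0$. Since $\hH^i(G)=0$ for $i<0$, the map
$\hH^i(K)\to\hH^i(F)$ is an isomorphism for $i<0$ and injective for $i=0$.
Hence
\begin{align*}
w_{\phi}(F_{>\phi})-w_{\phi}(K_{>\phi})=w_{\phi}(\hH^0(F)/\hH^0(K))\ge0.
\end{align*}
\end{proof}
Suppose that $\dD$ is $\mathbb{C}$-linear and that $\bigoplus_k\Hom(E,F[k])$ is
always finite dimensional, so that the Euler pairing $\chi$ is defined. Let
$N(\dD)$ be the quotient of $K(\dD)$ by the classes $v$ with $\chi(v,-)=0$, and
suppose that it is finitely generated. Then $\Stab(\dD)$ consists of the
pre-stability conditions such that $Z$ factors through $N(\dD)$ and the
\textit{support property} holds: for a norm on $N(\dD)_{\mathbb{R}}$, the ratio
$\lVert E\rVert/\lvert Z(E)\rvert$ is bounded on the non-zero objects of
$\bigcup_{\phi}\pP(\phi)$.

\subsection{Graded matrix factorizations}\label{subsec:MF}
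We allow $n=0$ and $W=0$; the integer $d$ is part of the data. We extend
(\ref{MF}) to a sequence $\delta\colon E^i\to E^{i+1}$, $i\in\mathbb{Z}$, by
the rule $E^{i+2}=E^i(d)$. All maps and decompositions below respect this rule.
Let $\Hom^k(E,F)$ be the space of families of graded homomorphisms
$E^i\to F^{i+k}$. The differential $f\mapsto\delta f-(-1)^kf\delta$ makes
$\Hom^{\bullet}(E,F)$ a complex, whose $H^0$ is the space $\Hom(E,F)$ of
morphisms in $\HMF(W)$ (cf.~\cite[Section~3]{Orl}). Shifts and cones are
defined as for complexes. A termwise short exact sequence of matrix
factorizations splits termwise, and so gives a distinguished triangle.

Let $\mm=(x_1,\cdots,x_n)$. We call $E$ \textit{minimal} if
$\delta(E)\subset\mm E$. A non-zero constant entry of $\delta$ can be split off
by row and column operations, together with a contractible summand. Thus each
object is isomorphic to a minimal one. A homotopy equivalence between minimal
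factorizations is invertible modulo $\mm$, hence is a termwise isomorphism by
Nakayama's lemma.

The sequence $E/\mm E$ is a complex of vector spaces, and the invariant $r$ of
the introduction is
\begin{align*}
r(E)=\dim H^0(E/\mm E)+\dim H^1(E/\mm E).
\end{align*}
It equals $\rank E^0+\rank E^1$ when $E$ is minimal.
\begin{lem}\label{lem:r}
(i) We have $r(E)\ge1$ unless $E\cong0$.

(ii) For a distinguished triangle $E'\to E\to E''$, we have
$r(E)\le r(E')+r(E'')$.

(iii) On a set of objects with $r$ bounded, $Z_G$ takes finitely many values.
\end{lem}
\begin{proof}
Passing to a minimal factorization gives (i), and shows that $Z_G(E)$ is a sum
of $r(E)$ numbers of the form $\pm\zeta^j$, which gives (iii). The long exact
cohomology sequence gives (ii).
\end{proof}
We say that $W$ has an isolated singularity if the Jacobian ring
$J=A/(\partial_1W,\cdots,\partial_nW)$ is finite dimensional. This assumption
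enters only through the following lemma, which is proved in the Appendix.
\begin{lem}\label{lem:num}
Suppose that $W$ has an isolated singularity. Then $\chi$ is defined on
$\HMF(W)$, the group $N(W)\cneq N(\HMF(W))$ is finitely generated, and $Z_G$
factors through it. Moreover there is a norm on $N(W)_{\mathbb{R}}$ with
$\lVert E\rVert\le r(E)$ for all $E$.
\end{lem}

\section{Lifting t-structures from a hyperplane}\label{sec:lift}
In this section we carry out the first half of the induction step for
Theorem~\ref{thm:ind}.

\subsection{Summary of the result}\label{subsec:setup}
Let $n\ge1$, and set
\begin{align*}
x=x_n,\quad a=a_n,\quad \ov{A}=\mathbb{C}[x_1,\cdots,x_{n-1}],\quad
\ov{W}=W|_{x=0}.
\end{align*}
The restriction $E\mapsto\ov{E}=E/xE$ is an exact functor
$\HMF(W)\to\HMF(\ov{W})$. It commutes with $\tau$, and preserves $Z_G$, $r$ and
minimality.

We assume that Theorem~\ref{thm:ind} holds for $\ov{W}$, with a pre-stability
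condition $(Z_G,\oP)$ and a constant $C$. By Lemma~\ref{lem:r}, each
$E\in\HMF(W)$ satisfies
\begin{align}\label{mass}
r(E)\le C\sum_F\lvert Z_G(F)\rvert
\end{align}
where $F$ runs over the HN factors of $\ov{E}$. We fix
\begin{align*}
m\cneq\max\{d,3\},\quad \eta\cneq1/m.
\end{align*}
Then $2\eta<1$, and the grade shift $(a)$ increases the phases in $\oP$ by
$2a/d\ge2\eta$. For $t\in\mathbb{R}$, we define extension closed subcategories
of $\HMF(W)$ by
\begin{align*}
\qQ_{\le t}&\cneq\{E:\ov{E}\in\oP(\le t)\},\\
\qQ_{>t}&\cneq\{E:\ov{E}\in\oP(>t-1+2\eta),\ \Hom(E,\qQ_{\le t})=0\}.
\end{align*}
The functors $[1]$ and $\tau$ carry these subcategories to those with index
$t+1$ and $t+2/d$ respectively. The result of this section is:
\begin{prop}\label{prop:lift}
The pairs $(\qQ_{>t},\qQ_{\le t})$ form a chain of t-structures on $\HMF(W)$.
\end{prop}

\subsection{Elementary modifications}
We have two sources of objects in $\qQ_{>t}$.
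\begin{lem}\label{lem:vanish}
If $\ov{E}\in\oP(>t)$, then $E\in\qQ_{>t}$.
\end{lem}
\begin{proof}
Let $G\in\qQ_{\le t}$. As $\Hom(\ov{E},\ov{G})=0$, the exact sequence
\begin{align*}
0\to\Hom^{\bullet}(E(a),G)\stackrel{x}{\to}\Hom^{\bullet}(E,G)\to
\Hom^{\bullet}(\ov{E},\ov{G})\to0
\end{align*}
shows that $\Hom(E(a),G)$ surjects onto $\Hom(E,G)$. The object $E(a)$
satisfies the same hypothesis as $E$, so $\Hom(E(ka),G)$ surjects onto
$\Hom(E,G)$ for all $k\ge0$. For $k\gg0$ there is no non-zero graded
homomorphism $E^i(ka)\to G^i$. Hence $\Hom(E,G)=0$.
\end{proof}
\begin{lem}\label{lem:modify}
Let $E\in\HMF(W)$, and set $U=\ov{E}_{>t}$, $L=\ov{E}_{\le t}$. There are a
morphism $E\to E^{+}$ whose fiber lies in $\qQ_{>t}$, and a distinguished
triangle
\begin{align}\label{flip}
L\to\ov{E^{+}}\to U(a).
\end{align}
\end{lem}
\begin{proof}
We first arrange that $u\colon U\to\ov{E}$ is a termwise split injection.
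Consider the matrix factorization $I$ of $W$ given by
\begin{align*}
I^i=(U^i\oplus U^{i+1})\otimes_{\ov{A}}A,\quad \delta(v,v')=(v',Wv).
\end{align*}
It is contracted by the homotopy $(v,v')\mapsto(0,v)$. So we may replace $E$ by
$E\oplus I$, and $u$ by the termwise split injection
$v\mapsto(u(v),v,\delta v)$. We may then take $L=\ov{E}/U$.

By lifting homogeneous bases, we write
$E^i=\widetilde{U}^i\oplus\widetilde{L}^i$ with free summands such that
$\widetilde{U}^i$ restricts to $U^i$. Since $\delta$ preserves $U$, we have
$\delta(\widetilde{U})\subset\widetilde{U}\oplus x\widetilde{L}$. Therefore
\begin{align*}
E^{+}\cneq x^{-1}\widetilde{U}\oplus\widetilde{L}\subset E\otimes_AA[x^{-1}]
\end{align*}
is preserved by $\delta$, and is a matrix factorization of $W$ containing $E$.
The inclusions $xE^{+}\subset E\subset E^{+}$ have quotients $E/xE^{+}=L$ and
$E^{+}/E=U(a)$. This gives (\ref{flip}).

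Let $N$ be the fiber of $E\to E^{+}$. The restriction of this morphism is the
composition $\ov{E}\to L\to\ov{E^{+}}$, so there is a distinguished triangle
\begin{align*}
U\to\ov{N}\to U(a)[-1].
\end{align*}
Hence $\ov{N}\in\oP(>t-1+2\eta)$. Next let $G\in\qQ_{\le t}$. A homomorphism of
modules from $E$ to $G$ extends to $E^{+}$ exactly when it sends
$\widetilde{U}$ into $xG$, and the extension is unique. Thus
\begin{align*}
0\to\Hom^{\bullet}(E^{+},G)\to\Hom^{\bullet}(E,G)\to
\Hom^{\bullet}(U,\ov{G})\to0
\end{align*}
is exact. The cone of the first map is $\Hom^{\bullet}(N,G)$, and we obtain
$\Hom(N,G)\cong\Hom(U,\ov{G})=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lift}}
\begin{proof}
Each object lies in some $\qQ(s,t]$ by Lemma~\ref{lem:vanish}. The other
conditions are clear from the definitions, except for the existence of a
truncation triangle of a given object $E$ at a given $t$. Applying
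Lemma~\ref{lem:modify} repeatedly, we obtain
\begin{align*}
E=E_0\to E_1\to E_2\to\cdots,\quad E_{k+1}=E_k^{+}.
\end{align*}
Let $U_k\to\ov{E}_k\to L_k$ be the truncation triangle at $t$ with respect to
$\oP$. Using (\ref{flip}), we define $f_k$ to be the composition
\begin{align*}
f_k\colon L_k\to\ov{E}_{k+1}\to L_{k+1}.
\end{align*}
\begin{step}
The morphism $f_k$ is an isomorphism for $k\gg0$.
\end{step}
The fiber $K_k$ of $f_k$ fits into distinguished triangles
\begin{align}\label{Kk}
L_{k+1}[-1]\to K_k\to L_k,\quad U_k(a)[-1]\to K_k\to U_{k+1}.
\end{align}
Hence $K_k\in\oP(t-1+2\eta,t]$. Put $s=t-1+\eta$, so that this interval is
$(s+\eta,s+1-\eta]$. Each HN factor $F$ of $K_k$ satisfies
$\lvert Z_G(F)\rvert\ge r(F)/C\ge1/C$. Therefore
\begin{align*}
w_s(K_k)\ge\sin(\pi\eta)/C \quad\mbox{ unless } K_k\cong0.
\end{align*}
The fiber of the composition $L_0\to L_k$ is a successive extension of
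$K_0,\cdots,K_{k-1}$, so it lies in $\oP(>s)$. Since $L_k\in\oP(\le s+1)$,
Lemma~\ref{lem:bound} gives
\begin{align*}
w_s(K_0)+\cdots+w_s(K_{k-1})\le w_s((L_0)_{>s}).
\end{align*}
The right hand side is independent of $k$. Hence only finitely many $K_k$ are
non-zero.
\begin{step}
Construction of the truncation.
\end{step}
If $f_k$ is an isomorphism, then $\ov{E}_{k+1}\to L_{k+1}$ has a section, and
$U_{k+1}\cong U_k(a)$ by (\ref{Kk}). So there are minimal factorizations $U$,
$L$ of $\ov{W}$, independent of $k$, such that for $k\gg0$
\begin{align*}
U_k\cong U(ka),\quad L_k\cong L,\quad \ov{E}_k\cong U(ka)\oplus L.
\end{align*}
We replace $E_k$ by a minimal factorization. Then the last isomorphism is a
termwise one (cf.~Subsection~\ref{subsec:MF}), and it lifts to isomorphisms of
graded modules
\begin{align*}
E_k^i\cong(U^i\otimes_{\ov{A}}A)(ka)\oplus(L^i\otimes_{\ov{A}}A).
\end{align*}
For $k\gg0$, every graded homomorphism from $(U^i\otimes_{\ov{A}}A)(ka)$ to
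$L^{i+1}\otimes_{\ov{A}}A$ vanishes for degree reasons. Thus $\delta$ preserves
the first summands, and we have an exact sequence of matrix factorizations
\begin{align*}
0\to E'\to E_k\to E''\to0,\quad \ov{E'}\cong U_k,\quad \ov{E''}\cong L_k.
\end{align*}
Here $E''\in\qQ_{\le t}$, and $E'\in\qQ_{>t}$ by Lemma~\ref{lem:vanish}. Each
of the morphisms
\begin{align*}
E=E_0\to E_1\to\cdots\to E_k\to E''
\end{align*}
has its fiber in $\qQ_{>t}$, hence so does their composition. This is the
required truncation of $E$.
\end{proof}

\section{Construction of a Gepner type stability condition}\label{sec:const}
In this section we finish the induction step, and prove
Theorems~\ref{thm:ind} and~\ref{thm:main}. In the first two subsections we keep
the assumptions of Subsection~\ref{subsec:setup}.

\subsection{Torsion pairs defined by $Z_G$}
For $s\le t$, let $\Sigma[s,t]\subset\mathbb{C}$ be the closed sector of the
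numbers $\rho e^{\sqrt{-1}\pi\theta}$ with $\rho\ge0$ and $s\le\theta\le t$. If
$t-s\le1-\eta$, it is closed under addition, and the projection to its bisector
shows that
\begin{align}\label{sector}
\Bigl\lvert\sum_iz_i\Bigr\rvert\ge c\sum_i\lvert z_i\rvert
\quad\mbox{ for } z_i\in\Sigma[s,t],\quad c\cneq\sin(\pi\eta/2).
\end{align}
For $\phi\in\mathbb{R}$, we consider the heart
\begin{align*}
\bB_{\phi}\cneq\qQ(\phi-\eta,\phi+1-\eta]
\end{align*}
and its subcategories
\begin{align*}
\tT_{\phi}&\cneq\{E\in\bB_{\phi}: w_{\phi}(G)>0
\mbox{ for every non-zero quotient } G \mbox{ of } E\},\\
\fF_{\phi}&\cneq\{E\in\bB_{\phi}: w_{\phi}(K)\le0
\mbox{ for every subobject } K \mbox{ of } E\}.
\end{align*}
By the definition of the chain $\qQ$, we have
\begin{align}\label{range}
E\in\qQ(s,t]\ \Longrightarrow\ \ov{E}\in\oP(s-1+2\eta,t].
\end{align}
We apply (\ref{filt}) to an object $E\in\bB_{\phi}$, with
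$t_j=\phi+1-(j+1)\eta$ for $0\le j\le m$. By (\ref{range}), this gives a
filtration in $\bB_{\phi}$ whose factors $G_j=E_j/E_{j-1}$ satisfy
\begin{align}\label{slices}
0=E_0\subset\cdots\subset E_m=E,\quad
\ov{G}_j\in\oP(\phi-(j-1)\eta,\ \phi+1-j\eta].
\end{align}
\begin{lem}\label{lem:F}
Set $C'=Cc^{-m}$. For every $E\in\fF_{\phi}$, we have
\begin{align*}
Z_G(E)\in\Sigma[\phi-1+\eta,\phi],\quad r(E)\le C'\lvert Z_G(E)\rvert.
\end{align*}
\end{lem}
\begin{proof}
We show by induction on $1\le j\le m$ that the terms of (\ref{slices}) satisfy
\begin{align*}
Z_G(E_j)\in\Sigma[\phi-(j-1)\eta,\phi],\quad
r(E_j)\le Cc^{-j}\lvert Z_G(E_j)\rvert.
\end{align*}
With $F$ running over the HN factors of $\ov{G}_j$, we have
\begin{align*}
Z_G(E_j)=Z_G(E_{j-1})+\sum_FZ_G(F).
\end{align*}
All terms on the right lie in the sector
$\Sigma[\phi-(j-1)\eta,\phi+1-j\eta]$ of width $1-\eta$. This follows from
(\ref{slices}) and the induction hypothesis, or from $E_0=0$ if $j=1$. So
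$Z_G(E_j)$ lies in this sector too. As $w_{\phi}(E_j)\le0$, the first claim
follows. By (\ref{mass}) and (\ref{sector}), we also have
\begin{align*}
r(E_j)\le r(E_{j-1})+r(G_j)
&\le Cc^{1-j}\Bigl(\lvert Z_G(E_{j-1})\rvert+\sum_F\lvert Z_G(F)\rvert\Bigr)\\
&\le Cc^{-j}\lvert Z_G(E_j)\rvert.
\end{align*}
\end{proof}
\begin{prop}\label{prop:torsion}
The pair $(\tT_{\phi},\fF_{\phi})$ is a torsion pair on $\bB_{\phi}$.
\end{prop}
\begin{proof}
Taking images shows that $\Hom(\tT_{\phi},\fF_{\phi})=0$. Let us fix
$E\in\bB_{\phi}$. We claim that $Z_G$ takes finitely many values on the
subobjects $K\subset E$ with $w_{\phi}(K)\ge0$.

Let $\psi$ be either of $\phi\pm\eta$. By (\ref{range}), both $\ov{K}$ and
$\ov{E/K}$ lie in $\oP(\psi-1,\psi+1]$. With $F$ running over the HN factors of
$\ov{K}$, Lemma~\ref{lem:bound} gives
\begin{align*}
\sum_F\lvert w_{\psi}(F)\rvert=2w_{\psi}(\ov{K}_{>\psi})-w_{\psi}(K)
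\le2w_{\psi}(\ov{E}_{>\psi})-w_{\psi}(K).
\end{align*}
We add these two inequalities and use
\begin{align*}
w_{\phi-\eta}(K)+w_{\phi+\eta}(K)=2\cos(\pi\eta)w_{\phi}(K)\ge0.
\end{align*}
It follows that
$\sum_F(\lvert w_{\phi-\eta}(F)\rvert+\lvert w_{\phi+\eta}(F)\rvert)$ is
bounded independently of $K$. Since $0<2\eta<1$, the summand is the value at
$Z_G(F)$ of a fixed norm on the real vector space $\mathbb{C}$. Hence $r(K)$ is
bounded by (\ref{mass}), and Lemma~\ref{lem:r} proves the claim.

By the claim, $w_{\phi}$ attains a maximum on the subobjects of $E$. Each
maximizer $K$ satisfies $E/K\in\fF_{\phi}$. If $K'\subsetneq K$ are two
maximizers, then $K/K'\subset E/K'$ is a non-zero object of $\fF_{\phi}$, so
$Z_G(K')\neq Z_G(K)$ by Lemma~\ref{lem:F}. Using the claim again, we find a
maximizer $K$ which is minimal under inclusion. Then $w_{\phi}(K')<w_{\phi}(K)$
for all $K'\subsetneq K$, which means that $K\in\tT_{\phi}$.
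\end{proof}

\subsection{The tilted t-structures}
Let $(\rR_{>\phi},\rR_{\le\phi})$ be the tilting (\ref{tilt}) associated with
this torsion pair:
\begin{align*}
\rR_{>\phi}\cneq\langle\qQ_{>\phi+1-\eta},\tT_{\phi}\rangle_{\rm{ex}},\quad
\rR_{\le\phi}\cneq\langle\fF_{\phi},\qQ_{\le\phi-\eta}\rangle_{\rm{ex}}.
\end{align*}
We have $w_{\phi+1}(E[1])=w_{\phi+2/d}(\tau E)=w_{\phi}(E)$. So $[1]$ and
$\tau$ carry this t-structure to those with index $\phi+1$ and $\phi+2/d$
respectively.

In (\ref{slices}), the quotient $G_m$ of $E$ has $w_{\phi}(G_m)\le0$, and the
subobject $G_1$ has $w_{\phi}(G_1)>0$ unless it is zero. Thus $G_m=0$ if
$E\in\tT_{\phi}$, and $G_1=0$ if $E\in\fF_{\phi}$. Therefore
\begin{align}\label{sandwich}
\rR_{>\phi}\subset\qQ_{>\phi},\quad \rR_{\le\phi}\subset\qQ_{\le\phi+1-2\eta}.
\end{align}
\begin{lem}\label{lem:phase}
Let $\lvert\phi-\psi\rvert\le\eta$ and $0\neq E\in\rR_{>\phi}\cap\rR_{\le\psi}$.
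Then $r(E)\le C'\lvert Z_G(E)\rvert$, and
$Z_G(E)\in\mathbb{R}_{>0}e^{\sqrt{-1}\pi\theta}$ for some $\theta$ with
$\phi<\theta\le\psi$. In particular there is no such $E$ if $\psi\le\phi$.
\end{lem}
\begin{proof}
By (\ref{sandwich}), $E$ lies in
$\qQ(\phi,\psi+1-2\eta]\subset\bB_{\phi}\cap\bB_{\psi}$, hence in
$\tT_{\phi}\cap\fF_{\psi}$. Lemma~\ref{lem:F} gives the inequality. It also
shows that $Z_G(E)$ is non-zero, with argument $\pi\theta$ for some
$\theta\in[\psi-1+\eta,\psi]$. Then $-1\le\theta-\phi\le\eta$, and
$w_{\phi}(E)>0$ forces $\theta>\phi$.
\end{proof}
\begin{lem}\label{lem:chain}
The t-structures $(\rR_{>\phi},\rR_{\le\phi})$ form a chain.
\end{lem}
\begin{proof}
Each object lies in some $\qQ(s,t]\subset\rR(s-1+\eta,t+\eta]$. It remains to
show that $\rR_{>\phi}\subset\rR_{>\psi}$ for $\psi\le\phi\le\psi+\eta$. Let
$E\in\rR_{>\phi}$, and take a distinguished triangle $E'\to E\to E''$ with
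$E'\in\rR_{>\psi}$ and $E''\in\rR_{\le\psi}$. By (\ref{sandwich}), we have
\begin{align*}
E'[1]\in\qQ_{>\psi+1}\subset\qQ_{>\phi+1-\eta}\subset\rR_{>\phi}.
\end{align*}
So $E''\in\rR_{>\phi}\cap\rR_{\le\psi}$, and $E''=0$ by Lemma~\ref{lem:phase}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:ind} and Theorem~\ref{thm:main}}
\label{subsec:final}
\begin{proof}[Proof of Theorem~\ref{thm:ind}]
We argue by induction on $n$.
\begin{sstep}
The case $n=0$.
\end{sstep}
Here $A=\mathbb{C}$, $W=0$, and minimal factorizations have $\delta=0$. Let $S$
be the object with $S^0=\mathbb{C}$ and $S^1=0$. The category is semisimple,
and its simple objects are $S(j)[k]$ for $j,k\in\mathbb{Z}$, subject only to
the identification $(d)=[2]$. We let $\pP_G(\phi)$ consist of the direct sums
of those $S(j)[k]$ with $2j/d+k=\phi$. Since $Z_G(S(j)[k])=(-1)^k\zeta^j$, the
theorem holds with $C=1$.
\begin{sstep}
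Semistable objects for $n\ge1$.
\end{sstep}
By the induction hypothesis, we have the chain $\rR$ of Lemma~\ref{lem:chain}.
We define
\begin{align*}
\pP_G(\phi)\cneq\bigcap_{\psi<\phi}\rR(\psi,\phi].
\end{align*}
The action of $[1]$ and $\tau$ on $\rR$ gives
\begin{align*}
\pP_G(\phi)[1]=\pP_G(\phi+1),\quad \tau\pP_G(\phi)=\pP_G(\phi+2/d).
\end{align*}
For $\phi>\psi$ we have $\pP_G(\phi)\subset\rR_{>\psi}$ and
$\pP_G(\psi)\subset\rR_{\le\psi}$, so $\Hom(\pP_G(\phi),\pP_G(\psi))=0$. By
Lemma~\ref{lem:phase}, each non-zero $E\in\pP_G(\phi)$ satisfies
\begin{align*}
Z_G(E)\in\mathbb{R}_{>0}e^{\sqrt{-1}\pi\phi},\quad
r(E)\le C'\lvert Z_G(E)\rvert.
\end{align*}
\begin{sstep}
Harder-Narasimhan filtrations.
\end{sstep}
By (\ref{filt}), it suffices to show that each $E\in\rR(\phi,\phi+\eta]$ has an
HN filtration with phases in $(\phi,\phi+\eta]$. Any subdivision of this
interval gives a filtration (\ref{filt}) of $E$. By Lemma~\ref{lem:phase}, its
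non-zero factors $F$ satisfy $Z_G(F)\in\Sigma[\phi,\phi+\eta]$ and
$\lvert Z_G(F)\rvert\ge1/C'$. By (\ref{sector}), there are at most
$C'\lvert Z_G(E)\rvert/c$ of them. We choose a subdivision for which their
number is largest.

Let $F\in\rR(s,t]$ be a non-zero factor, where $s<t$ are adjacent points of the
subdivision. Let $\pi\theta$, with $\theta\in(s,t]$, be the argument of
$Z_G(F)$. For $\psi\in(s,t]$, one of the two truncations of $F$ at $\psi$
vanishes, by the choice of the subdivision. So $F$ lies in $\rR(\psi,t]$ or in
$\rR(s,\psi]$. By Lemma~\ref{lem:phase}, the former holds if $\psi<\theta$, and
the latter if $\psi=\theta$. Hence $F\in\pP_G(\theta)$. The phases of the
successive non-zero factors decrease strictly, so we have an HN filtration.
This proves the theorem for $W$, with the constant $C'$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma_G=(Z_G,\pP_G)$ and $C$ be as in Theorem~\ref{thm:ind}. By
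Lemma~\ref{lem:num}, $Z_G$ factors through $N(W)$, and each $E\in\pP_G(\phi)$
satisfies
\begin{align*}
\lVert E\rVert\le r(E)\le C\lvert Z_G(E)\rvert.
\end{align*}
Thus $\sigma_G\in\Stab(\HMF(W))$, and it is of Gepner type.
\end{proof}
\begin{rmk}
Our argument concerns existence. For a description of a Gepner type stability
condition by twisted sheaves on a K3 surface, when $W$ defines a general cubic
fourfold containing a plane, see~\cite{TOK}. For uniqueness and for moduli
spaces of semistable objects, see~\cite{ALT}.
\end{rmk}

\section{Appendix: numerical classes of graded matrix factorizations}
In this section we prove Lemma~\ref{lem:num}. The arguments are standard
(cf.~\cite{Dyc}), and are included for completeness.

\subsection{A bound for the Euler pairing}
\begin{lem}\label{lem:hom}
If $W$ has an isolated singularity, then for all $E,F\in\HMF(W)$,
\begin{align*}
\sum_{k\in\mathbb{Z}}\dim\Hom(E,F[k])\le\dim J\cdot r(E)\,r(F).
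\end{align*}
\end{lem}
\begin{proof}
Take $E$ and $F$ minimal, and let $M=\Hom_A(E^0\oplus E^1,F^0\oplus F^1)$ be
the module of all $A$-linear maps. It is a $\mathbb{Z}/2\mathbb{Z}$-graded
complex of free $A$-modules of total rank $r(E)r(F)$. The maps of degree
divisible by $d$ span a direct summand of this complex over $\mathbb{C}$, with
cohomology $\bigoplus_k\Hom(E,F[k])$. So it is enough to bound
$\dim H^{\ast}(M)$.

Differentiating the matrix identity $\delta^2=W$ for $F$ shows that each
$\partial_iW$ acts on $M$ by an $A$-linearly null-homotopic map. If $J=0$, it
follows that $H^{\ast}(M)=0$. Otherwise $\partial_1W,\cdots,\partial_nW$ is a
regular sequence. Setting $M_i=M/(\partial_1W,\cdots,\partial_iW)M$, we have
exact sequences
\begin{align*}
0\to M_{i-1}\stackrel{\partial_iW}{\longrightarrow}M_{i-1}\to M_i\to0
\end{align*}
in which the first map is null-homotopic. Hence $H^{\ast}(M_{i-1})$ injects
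into $H^{\ast}(M_i)$, and
$\dim H^{\ast}(M)\le\dim M_n=\dim J\cdot r(E)r(F)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:num}}
\begin{proof}
The pairing $\chi$ is defined by Lemma~\ref{lem:hom}. The Riemann-Roch theorem
of Polishchuk-Vaintrob~\cite[Theorem~4.2.1]{PV}, for the group of $d$-th roots
of unity, expresses $\chi(E,F)$ as a bilinear form in classes $\ch(E)$,
$\ch(F)$ which lie in a finite dimensional vector space. So there are objects
$F_1,\cdots,F_l$ such that each function $\chi(-,F)$ is a linear combination of
the $\chi(-,F_i)$. These $l$ functions embed $N(W)$ into $\mathbb{Z}^l$. Thus
$N(W)$ is finitely generated, and $\sum_i\lvert\chi(-,F_i)\rvert$ is a norm on
$N(W)_{\mathbb{R}}$. By Lemma~\ref{lem:hom}, a positive multiple of this norm
is bounded by $r$.

It remains to show that $Z_G$ is numerical. For any $W$ with $n\ge1$, write
$W=\ov{W}+xV$ in the notation of Subsection~\ref{subsec:setup}. For
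$F\in\HMF(\ov{W})$, we define a matrix factorization $F^{\sharp}$ of $W$ by
\begin{align*}
(F^{\sharp})^i=(F^i\oplus F^{i+1}(-a))\otimes_{\ov{A}}A,\quad
\delta(v,v')=(\delta v+xv',\ Vv-\delta v').
\end{align*}
The surjection $F^{\sharp}\to F$ sending $(v,v')$ to $v$ modulo $x$ commutes
with $\delta$. Its kernel is contracted by the homotopy $(xv,v')\mapsto(0,v)$.
Hence $\Hom(E,F^{\sharp})\cong\Hom(\ov{E},F)$ for all $E\in\HMF(W)$.

Applying this construction $n$ times to the object $S$ of
Subsection~\ref{subsec:final}, we obtain the Koszul factorization
$\kappa\in\HMF(W)$, which satisfies
\begin{align*}
\Hom(E,\kappa(j)[k])\cong\Hom(E/\mm E,S(j)[k]).
\end{align*}
The objects $S(j)[k]$ with $0\le j<d$ and $k\in\mathbb{Z}$ list each simple
object once, and the dimension of the right hand side is the multiplicity of
$S(j)[k]$ in $E/\mm E$. Therefore
\begin{align*}
Z_G(E)=Z_G(E/\mm E)=\sum_{j=0}^{d-1}\zeta^j\chi(E,\kappa(j)),
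\end{align*}
which depends only on the class of $E$ in $N(W)$.
\end{proof}

\end{document}
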